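\documentclass[reqno]{amsart}
\usepackage[centering,textwidth=6.5in,textheight=9in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\ep{\varepsilon}
\def\pa{\partial}

\begin{document}

\title{Hyperbolicity and the Bernoulli property of convex billiards with continuous curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known chaotic convex billiards, such as the stadium and the asymmetric lemons, have corners or jumps of curvature, and no sufficiently smooth oval is ergodic. It has been asked since 1974 how smooth a chaotic convex table can be. We prove that there are $C^2$ tables of positive curvature whose billiard maps are hyperbolic and Bernoulli, and that they are $C^2$-dense among all tables of positive curvature.
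\end{abstract}

\maketitle

\section{Introduction}

A {\it billiard} describes a point that travels along straight lines in a planar domain and is reflected elastically at the boundary. It is {\it hyperbolic} if the Lyapunov exponent of the billiard map is positive almost everywhere for Liouville measure. It is {\it Bernoulli} if this map is isomorphic to a Bernoulli shift. In that case it is ergodic and mixing.

Sina\v{\i} \cite{Si} obtained chaotic billiards from dispersing walls. Bunimovich \cite{Bu} found convex ones, among them the stadium, and Wojtkowski \cite{Wo} treated a large class of focusing walls by invariant cones. Strictly convex examples came much later. Bunimovich, H.-K.~Zhang and P.~Zhang \cite{BZZ} and Jin and Zhang \cite{JZ} proved the hyperbolicity of certain intersections of two disks, the asymmetric lemons. Fan and Hasselblatt \cite{FH} showed that some of these are Bernoulli.

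All these convex tables have corners or jumps of curvature. Call a convex table an {\it oval} if its boundary is $C^2$ and has positive curvature. Lazutkin \cite{La} and Douady \cite{Do} proved that a sufficiently smooth oval has caustics, so it is not ergodic. The question of which smoothness separates the two behaviors dates from 1974. Bunimovich and Grigo \cite{BG} give its history, and prove that natural $C^2$ smoothings of the stadium have elliptic orbits. Generic $C^1$ convex tables are weakly mixing, by a theorem of Stepin and Troubetzkoy (see \cite{Tr}). Positive metric entropy is dense among smooth ovals \cite{Den}, where it coexists with caustics. We show that continuity of the curvature is no obstacle to chaos on the whole phase space.

\begin{thm}\label{main}
Every $C^2$-neighborhood of an oval contains an oval whose billiard map is hyperbolic and Bernoulli. Its curvature can be taken to have modulus of continuity $C\exp(-c|\log t|^{1/10})$.
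\end{thm}

For example, there is such a table whose curvature is continuous and lies between $0.999$ and $1.001$.

We do not use invariant cones. We add to the support function a series of independent random bumps, and show that almost every resulting table has the required properties. The main step is to rule out almost invariant sets. Seen from a typical boundary point, such a set is determined by so little information that it is nearly independent of the slope of the mirror there. Since it must also be compatible with the reflection, it is trivial. This gives the ergodicity of all powers of the billiard map. We then join the past of one orbit to the future of another, and apply a theorem of Berbee.

\begin{remark}
Blumenthal, Xue and Young \cite{BXY} obtained hyperbolicity from noise that is renewed at each step. Random perturbations in balls of many radii are used in the recent proof that $C^1$-generic volume-preserving diffeomorphisms are ergodic \cite{Gen}. A bump on a mirror, however, is never renewed, and it acts on all directions at once. So we must control the returns of an orbit to one position, a difficulty related to that in \cite{KH}. Lemma \ref{separate} and Section \ref{splicing} borrow from the theory of random operators \cite{KS,We,FS}. The passage from product structure to the Bernoulli property goes back to \cite{OW,Le,Pe}.
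\end{remark}

\begin{remark}
Our modulus is smaller than every power of $1/|\log t|$, but it is not H\"older. The proof gives neither a $C^{2+\alpha}$ table nor a rate of mixing.
\end{remark}

\section{Preliminaries}

\subsection{The random tables}\label{tables}
Let $\bT=\bR/2\pi\bZ$ and $\nu(x)=(\cos x,\sin x)$. An oval has a support function $h\in C^2(\bT)$ with radius of curvature $R=h+h''>0$. The boundary point with outer normal $\nu(x)$ is $\gamma(x)=h\nu+h'\nu'$, and we call $x$ its {\it position}.

The ovals whose orbits of periods $2$ and $3$ are finite in number and nondegenerate form a $C^2$-open and dense set \cite{DOP}. Fix a $C^\infty$ oval $h_0$ in this set. Let $j_1=100$ and $j_{k+1}=2^{j_k}$. Let $J$ consist of the integers $j\ge5$ outside the {\it gaps} $(j_k,10j_k^2]$. Fix a smooth function $\chi$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$.

For $j\in J$ put $\ell=2\pi2^{-j}$ and $\ep=\delta_0\exp(-j^{1/10})$. The {\it bump} of scale $\ell$ and amplitude $\ep$ at a point $o\in\ell\bZ/2\pi\bZ$ is
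\[
\ep\,\chi\Big(\frac{x-o}{\ell}\Big)\Big(\xi_1\ell\sin(x-o)+\xi_2\ell^2\cos(x-o)+\xi_3\big(1-\cos(x-o)\big)\Big).
\]
The coefficients of all the bumps are independent and uniform in $[-1,1]$. The bumps of one scale form a {\it layer}. Our table $h$ is the sum of $h_0$ and all the layers. Then $\|h-h_0\|_{C^2}\le C\delta_0$, and $h''$ has the modulus in Theorem \ref{main}. We fix an arbitrary sufficiently small $\delta_0>0$.

The {\it cell} of a bump is $\{|x-o|\le\ell/2\}$ and its {\it core} is $\{|x-o|\le2\ell\}$. On the core, $\xi_1$ translates the mirror along $\nu'(o)$, $\xi_2$ translates it along $\nu(o)$, and $\xi_3$ adds $\ep\xi_3$ to $R$. To {\it kick} a bump is to draw its coefficient $\xi_1$ again.

\subsection{The phase space}
Let $z=(\phi,p)$ denote the line $\langle\cdot,\nu(\phi)\rangle=p$ with direction $\nu'(\phi)$. Let $\cL$ be the set of lines meeting a large disk, with the probability measure $\mu$ proportional to $d\phi\,dp$. Let $\cL_h$ be the set of lines crossing the table. A reflection at position $x$ with angle $\theta\in(0,\pi)$ is
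\begin{equation}\label{refl}
T:\ (x-\theta,\ h(x)\cos\theta-h'(x)\sin\theta)\ \mapsto\ (x+\theta,\ h(x)\cos\theta+h'(x)\sin\theta).
\end{equation}
We let $T$ fix the lines outside $\cL_h$. Then $T$ preserves $\mu$, which is Liouville measure on $\cL_h$. By \eqref{refl}, changing a bump does not affect a reflection whose position is outside its support.

\subsection{The billiard map}\label{map}
Let $s_i$ be the arclength coordinates along an orbit, and $\tau_i$ the chord lengths. Orbits are the critical points of $\sum\tau_i$. The Hessian $\cH$ of this sum is tridiagonal, with
\begin{equation}\label{hess}
\cH_{i,i+1}=b_i=\frac{\sin\theta_i\sin\theta_{i+1}}{\tau_i},\qquad
\cH_{ii}=\sin^2\theta_i\Big(\frac1{\tau_{i-1}}+\frac1{\tau_i}\Big)-\frac{2\sin\theta_i}{R(x_i)},
\end{equation}
and $\mu$ is proportional to $b_i\,ds_i\,ds_{i+1}$. The numbers $\sin\theta_i$, $\sin\theta_{i+1}$, $\tau_i$ and $|x_i-x_{i+1}|$ are comparable. Hence $x_{i+1}=F(x_{i-1},x_i)$ with $F$ uniformly Lipschitz. By time reversibility, $x_{i-1}=F(x_{i+1},x_i)$.

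As $\sin\theta_i\to0$, the $i$-th row of $\cH$ divided by $b_i$ tends to $(1,2,1)$. So in the coordinates $(s_0,s_1)$, the billiard map extends to a $C^1$ diffeomorphism of the torus.

An interval of times $I$ is {\it $m$-regular} if consecutive positions in it are at least $1/m$ apart. We write $B$ for any factor $m^C$. An {\it $e$-return} is a pair $i<j$ with $|x_i-x_j|<e$, and its {\it sum} is $i+j$. Let $d(I)$ be the least distance between two positions in $I$. We call $I$ {\it $e$-separated} if $d(I)\ge e$.

\subsection{Kicks}
\begin{lem}\label{kick}
Suppose that $z$ is reflected, with $\sin\theta\ge c/m$, in the cell of a bump of scale $\ell\le m^{-10}$ and amplitude $\ep\ge1/m$. Let $X$ be the velocity of the unit rotation of $Tz$ about the reflection point. Then
\begin{equation}\label{speed}
\pa_{\xi_1}Tz=-\frac{2\ep\ell}{R(x)}\big(X+O(m\ell)\big).
\end{equation}
After a kick, the next position has density at most $B/\ell$. If the bump of scale $\ell$ at the next reflection is also kicked, the line leaving that reflection has density at most $B/\ell^2$.
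\end{lem}
\begin{proof}
Differentiating \eqref{refl} with $z$ fixed gives $\pa_{\xi_1}x=-\ep\ell\sin(\theta+o-x)/(R\sin\theta)$. So $x$ stays in the core, and the reflection point slides along $z$ with speed $O(\ep m\ell^2)$. This proves \eqref{speed}. It follows that the next position moves monotonically, with speed comparable to $\ep\ell$.

By reversibility, the second kick acts to first order as a rotation of the middle chord about its other end. The two rotation vectors make an angle at least $c/m$. So the map from the two coefficients to the final line has Jacobian at least $\ell^2/B$. It is injective, because two curves whose tangents are within $O(m\ell)$ of these two directions meet at most once.
\end{proof}

\subsection{Refreshing layers}\label{fresh}
To {\it refresh} a layer is to replace it by an independent copy at each reflection. A regular $\ell$-separated segment, with $\ell\le m^{-10}$, has the same law whether or not some layers of scale at most $\ell/1000$ are refreshed. Indeed, at each step compute the position without these layers. It is within $\ell/100$ of the true one. Then reveal the bumps of these layers that come within $\ell/10$ of it. These determine the reflection, and no bump is revealed twice.

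\section{Almost invariant sets and hyperbolicity}

\subsection{Notation}\label{notation}
For a large integer $k$ put
\[
n=2^{j_k^2},\qquad L=\log^3n,\qquad r=e^{-L}.
\]
Let $\sigma$ be a scale comparable to $\exp(-L^{5/2})$. Asymptotic notation refers to $k\to\infty$. All layers with scale in $[\sigma,n^{-10}]$ are present. Their amplitudes are $n^{-o(1)}$, and $n=r^{-o(1)}$.

A {\it path} is a sequence of lines $z_i$ produced by the billiard when the layers of scale at most $\sigma$ are refreshed. The other layers are {\it frozen}. The reflection from $z_i$ to $z_{i+1}$ has position $x_i$ and angle $\theta_i$. Given the frozen layers, a path is a Markov chain, whose operator $K$ preserves $\mu$. Let $\bP$ be the joint law of the coefficients and the path, with $z_0$ distributed by $\mu$. It is stationary and invariant under time reversal. We use the same symbol for true orbits, where nothing is refreshed. Along regular paths the relations $x_{i\pm1}=F(x_{i\mp1},x_i)$ hold up to $O(\sigma)$.

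The gaps keep paths away from grazing. Let $R_*$ be the radius of curvature of $h_0$ together with the layers $j\le j_k$. Then $\|R_*\|_{C^2}=n^{o(1)}$, and the remaining layers have $C^1$ norm $O(n^{-10})$. For a chord $(\phi,p)$ with angles $\theta,\theta'$, formula \eqref{refl} gives
\[
\int_0^{\theta'}R_*(\phi+t)\sin t\,dt=\int_0^{\theta}R_*(\phi-t)\sin t\,dt+O(n^{-10}).
\]
By Taylor's formula, Lazutkin's quantity $R_*(x)^{2/3}\sin^2\theta$ changes by $O(n^{o(1)}\sin^4\theta+n^{-10})$ in one step. So its reciprocal $Y$ satisfies
\begin{equation}\label{adiabatic}
|Y_{i\pm1}-Y_i|\le n^{1/2}\qquad\text{if }Y_i\le n^4.
\end{equation}

\subsection{The main propositions}
The following three statements are proved in Sections \ref{returns}, \ref{pencils} and \ref{splicing}, respectively. In the first, $\sigma$ is any scale.

\begin{lem}\label{one}
Let $\ell_*\le m^{-10}$. Suppose that all layers with scale in $[\sigma,\ell_*]$ are present and have amplitude at least $1/m$. Then for $t\le m$ and $a\ge\sqrt\sigma$, both for paths and for orbits,
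\[
\bP\big([0,t]\text{ is $m$-regular and contains an $a$-return}\big)\le e^{C\log^2m}\,a/\ell_*.
\]
\end{lem}

\begin{pro}\label{sets}
Fix $q\ge1$. Let $u_i:\cL\to\{0,1\}$, $i\in\bZ/q\bZ$, depend measurably on the frozen layers, and suppose that $\bP(u_{i+1}(z_1)\ne u_i(z_0))\le r^2$ for all $i$. Then, uniformly in such functions,
\[
\bE\min_{a\in\{0,1\}}\mu\{z\in\cL_h:u_0(z)\ne a\}\to0.
\]
\end{pro}

For a stationary process $(X_i)$, let $\beta(t)\in[0,1]$ be the total variation distance between the joint law of $(X_i)_{i\le0}$ and $(X_i)_{i\ge t}$ and the product of their laws.

\begin{pro}\label{splice}
Cut $\bT$ into finitely many arcs, and let $X_i$ be the arc containing $x_i$. For almost every table, this process has $\beta(1)<1$ under Liouville measure.
\end{pro}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that almost surely each $T^q$ is ergodic on $\cL_h$. Let $f\in C(\cL)$ and $N=\lceil r^{-6}\rceil$. Put $c_0=1/N$ and $c_i=2(N-i)/N^2$ for $0<i<N$. Apply Lemma \ref{one} with $m=qN$, $\ell_*=m^{-10}$ and $a=\sqrt\sigma$. Irregular segments have probability $O(1/m)$. So, outside an event of probability $o(1)$, an orbit in $\cL_h$ is regular and $\sqrt\sigma$-separated for $m$ steps. By \S\ref{fresh},
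\begin{equation}\label{fejer}
\bE\int_{\cL_h}\Big(\frac1N\sum_{i<N}f\circ T^{qi}\Big)^2d\mu=\bE\int_{\cL_h}fg\,d\mu+o(1),\qquad g=\sum_{i<N}c_iK^{qi}f.
\end{equation}
Let $g_i=K^{q-i}g$ for $1\le i\le q$, with indices modulo $q$. Since $\|K^qg-g\|_\infty=O(1/N)$, expanding the squares gives $\sum_i\bE|g_{i+1}(z_1)-g_i(z_0)|^2=O(r^6)$. So the indicators of the sets $\{g_i>\lambda\}$ satisfy the hypothesis of Proposition \ref{sets} for all $\lambda$ outside a set of length $O(r)$. Integrating over $\lambda$, we see that the expected distance in $L^1(\cL_h)$ from $g$ to the constants tends to $0$.

The means of $g$ and $f$ over $\cL_h$ differ by $o(1)$. Hence, by \eqref{fejer}, the orthogonal projection of $f$ onto the $T^q$-invariant functions is almost surely constant on $\cL_h$. A countable dense set of $f$ now gives ergodicity.

Berbee's theorem (\cite{Be}, see also \cite[\S4]{Br}) says the following. If a stationary ergodic process has $\beta(1)<1$, then $\beta(t)\to1-1/q$ for some integer $q\ge1$, and its double tail field consists of $q$ atoms that the shift permutes cyclically. For the processes of Proposition \ref{splice}, the ergodicity of $T^q$ forces $q=1$. So they are weak Bernoulli, and hence Bernoulli \cite{FO}. The dyadic partitions of $\bT$ give increasing factors that together generate, since $(x_0,x_1)$ determines the orbit. An increasing limit of Bernoulli factors is Bernoulli \cite{Or}. Thus $T$ is almost surely Bernoulli.

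In particular $T$ has positive entropy. By Ruelle's inequality for $C^1$ maps \cite{Ru}, applied on the torus of \S\ref{map}, the mean Lyapunov exponent is at least the entropy. The exponent is constant by ergodicity, so $T$ is hyperbolic. Since $h_0$ ranges over a dense set and $\delta_0$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Orbit segments with close returns}\label{returns}

\subsection{Resampling}
We work under the hypotheses of Lemma \ref{one}. Put $d_j=\min_{0\le i<j}|x_i-x_j|$. An {\it $(s,e)$-modification} of an outcome changes boundedly many coefficients of scale at most $e/100$ and preserves $z_0,\dots,z_s$. It fixes $x_0,\dots,x_{s-1}$ and moves $x_s$ by less than $e/10$. It moves $x_{-1}$, $x_{s+1}$, $x_{s+2}$ and $x_{s+3}$ by at most $Be$.

We often split an event by fixing boundedly many indices, and boundedly many distances up to a factor $2$. This produces at most $B$ parts.

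\begin{lem}\label{resample}
Let $s<t\le m$ and $\sqrt\sigma\le a,a',e\le\ell_*$. Let $E$ be an event on which $[0,t]$ is $m$-regular. Let $E'$ contain all $(s,e)$-modifications of outcomes in $E$.
\begin{enumerate}
\item Suppose that on $E$ we have $d_s\ge e$ and $d_t\le a$, and that $[s,t]$ is $e$-separated or is a union of two $e$-separated intervals with a common endpoint. Then $\bP(E)\le B(a/e)\bP(E')$.
\item Suppose that $t\ge s+3$, and that on $E$ we have $d_s,d_{s+1}\ge e$, the interval $[s,t]$ is $e$-separated, and $x_{t-1},x_t$ lie within $a',a$ of $\{x_0,\dots,x_{s-1}\}$. Then $\bP(E)\le B(aa'/e^2)\bP(E')$.
\end{enumerate}
\end{lem}
We call $a/e$ and $aa'/e^2$ the {\it costs}.
\begin{proof}
(2) Split $E$ according to the cells, of scale about $e/100$, that contain $x_s$ and $x_{s+1}$. Fix $z_0$ and all coefficients except $\xi_1$ of these two bumps. If the resulting fiber meets that part of $E$, it lies in $E'$. On $E$ the later reflections avoid both bumps, so $z_t$ is the image of $z_{s+2}$ under a fixed area-preserving map. Also $z_t$ lies in a fixed set of measure at most $Baa'$. By Lemma \ref{kick}, $E$ occupies at most $Baa'/e^2$ of the fiber. Each outcome lies in boundedly many of these fibers, and (2) follows.

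(1) For $t=s+1$, argue in the same way with one kick. Next let $[s,t]$ be $e$-separated, and put $e'=\min(d_{s+1},e)$. If $e'\le a$, the one-step case suffices. Otherwise, kick at time $t-1$ if $d_{t-1}\ge e'$, and use (2) at scale $e'$ if $d_{t-1}<e'$. Either costs $a/e'$. If $e'<e$, finish with the one-step case at $s$, at cost $e'/e$.

For two intervals $[s,u]$ and $[u,t]$, put $e'=\min(d_u,e)$. If $e'\le a$, use $[s,u]$ alone. Otherwise use $[u,t]$ at scale $e'$, and then $[s,u]$ if $e'<e$. The costs again multiply to $a/e$.
\end{proof}

\subsection{Proof of Lemma \ref{one}}
Let $p(t,a)$ be the probability in question, with $a\le\ell_*$. It vanishes for $t=1$. Let $s=\lfloor t/2\rfloor$ and $e=\min(d[0,s],d[s,t],\ell_*)$. The case $e<a$ contributes at most $2p(\lceil t/2\rceil,a)$, if we let $p$ include shorter intervals.

Otherwise the return $(i,j)$ has $i<s<j$. By reversibility we may assume $d[0,s]\le d[s,t]$. Lemma \ref{resample}(1) on $[0,j]$ bounds each dyadic class of $e$ by $B(a/e)p(s,3e)$, or by $Ba/\ell_*$ when $e\asymp\ell_*$. Induction gives $p(t,a)\le B^{1+\log t}a/\ell_*$. Each of the $O(\log m)$ stages lowers the regularity threshold by at most $\ell_*$, which is harmless. \qed

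\subsection{Two returns}
We now use the parameters of \S\ref{notation}, with $m=n^3$ and $\ell_*=m^{-10}$. After a nearly perpendicular reflection an orbit retraces itself. This one coincidence produces many returns, all with the same sum. So we define $D(I)$ as the infimum of those $e$ for which $I$ contains two $e$-returns with different sums. If $D(I)\ge e$, then cutting $I$ at the integer part of half the common sum gives two $e$-separated intervals.

\begin{lem}\label{mirror}
Let $[0,t]$ be $m$-regular, $\sqrt\sigma\le e\le\ell_*$ and $D[0,t]<e$. Suppose that $d_i<e$ for all $s<i\le t$. Then $D(I)\le C_0e$ for $I=[0,\min(s+2,t)]$, or else $t\ge s+3$ and this holds for $I=[-1,s+1]$.
\end{lem}
\begin{proof}
Suppose that all $e$-returns in the first interval have the same sum $v$. Take an $e$-return $(i,j)$ with $i+j\ne v$ and $j$ least. Then $j\ge s+3$. For $s<u<j$ we have $0\le v-u\le s$ and $|x_u-x_{v-u}|<e$. Using this for $u=j-2$ and $u=j-1$, together with reversibility, we get $|x_j-x_{v-j}|\le Ce$. Here $v-j\ge-1$.

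Put $i'=i$ if $i\le s$, and $i'=v-i$ otherwise. Then $v-j$ and $i'$ are distinct and form a $Ce$-return in $[-1,s]$. Its sum differs from the sum $v$ of the return ending at $s+1$.
\end{proof}

\begin{pro}\label{two}
For $t\le2n$ and $a\ge r^{3/2}$,
\[
\bP\big(Y\le n^3\text{ on }[0,t],\ D[0,t]\le a\big)\le a^{1.2}r^{-o(1)}.
\]
\end{pro}
\begin{proof}
Let $\Lambda=e^{\sqrt L}$, so that $B=\Lambda^{o(1)}$ and $\Lambda^{\log n}=r^{-o(1)}$. Let $p(t,w)$ be the probability that $d[0,t]\,D[0,t]\le w$ and that $Y\le n^4+n\log w$ on $[0,t]$. For $w\ge r^3$ we prove
\begin{equation}\label{ind}
p(t,w)\le\Lambda^{300\log t}\,w^{0.6}
\end{equation}
by downward induction on $w$. It is trivial for $w\ge1$, and the case $w=a^2$ gives the proposition.

After splitting the event, there are two returns with different sums, at distances at most $a$ and $b$. Here $a\le b$ and $ab\asymp w$, and either $a=b$ or $D\ge b/2$. We shrink the interval so that both of its endpoints belong to these returns. If $b\ge\Lambda^{-11}$, then $a\le C\Lambda^{11}w$, and the bound $B^{1+\log t}a/\ell_*$ proved above is enough. So let $b<\Lambda^{-11}$, which forces $t\ge3$.

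For each remaining part $E$, it suffices to find $w'\ge\Lambda w$ and $t'$ such that
\begin{align}
\bP(E)&\le\Lambda^{-1/20}(w/w')^{0.6}\,p(t',w'),\qquad t'\le t,\label{gain}\\
\text{or}\qquad\bP(E)&\le\Lambda^{21}(w/w')^{0.6}\,p(t',w'),\qquad t'<0.9t.\label{short}
\end{align}
By \eqref{adiabatic}, the term $n\log w$ absorbs all changes of $Y$ below. Put $e_1=\Lambda b$ and $e_2=\Lambda^{10}b$.

\medskip\noindent{\bf Case 1.} Some $I=[s',s]\subset[-1,t+1]$ of length less than $0.9t$ has $D(I)\le C_0e_2$.

If $a\asymp b$, then \eqref{short} is immediate. Otherwise $[0,t]$ is a union of two $b/2$-separated intervals. Suppose that the closer return ends after $s$. If $d_s\le a$, replace it by the return ending at $s$. If not, apply Lemma \ref{resample}(1) from $s$ at scale $\min(d_s,b/2)$. Either this scale is $b/2$, and we stop, or a return at that scale now ends at $s$. If the current return begins before $s'$, do the same at $s'$ in reversed time.

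The total cost is $O(a/a')$ for some $a'\in[a,b]$. Afterwards $D(I)\le Be_2$ and $d(I)\le B\Lambda^{10}a'$. This gives \eqref{short} with $w'=B\Lambda^{20}a'b$.

\medskip
From now on Case 1 fails. For $i=1,2$ let $s_i$ be the last index with $d_{s_i}\ge e_i$. Let $s'$ be the first index whose position is at least $e_2$ from all later ones. By Lemma \ref{mirror} and its time reversal,
\[
t>s_1\ge s_2\ge0.9t-2,\qquad 1\le s'\le0.1t+2.
\]
Thus $[s_2,t]$ has length less than $0.9t$, and is a union of two $e_2$-separated intervals. Let $I_i$ be the interval given by Lemma \ref{mirror} for $s_i$ and $e_i$. Its length is at most $t$. It satisfies $D(I_i)\le Be_i$ after any $(s_i-1,e_i)$-modification.

\medskip\noindent{\bf Case 2.} There is an $e_1$-return in $[0,s_2]$, or symmetrically in $[s',t]$.

Apply Lemma \ref{resample}(1) from $s_2$ at scale $e_2$. If the closer return lies in $[0,s_2]$, aim at $t$. The cost is $b/e_2$, and $I_2$ gives $w'=Bae_2$. Otherwise aim at the end of the closer return. The cost is $a/e_2$, and $w'=Be_1e_2\le B(e_2/a)^{1.1}w$. In both cases \eqref{gain} holds.

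\medskip\noindent{\bf Case 3.} Every $e_1$-return $(i,j)$ has $i<s'$ and $j>s_2$.

If $t\le4$, then $i\le1$ and $j\ge t-1$. Consecutive positions are far apart, so the two returns are $(0,t-1)$ and $(1,t)$. The segment is then close to an orbit of $h_0$ of period $2$ or $3$. Near such an orbit, the map $z_1\mapsto(x_{t-1}-x_0,x_t-x_1)$ is a diffeomorphism with Jacobian at least $c$, by nondegeneracy and the smallness of $\delta_0$. Hence $\bP(E)\le Cw$.

If $t\ge5$, then $s'<s_2$. Write $s=s_1$ and $e=e_1$. The interval $[s-1,t]$ is $e$-separated. The two returns end at different times $u<t$, since otherwise their beginnings would form an $e$-return before $s'$. Let $a_u$ and $a_t$ be the bounds for their distances, so that $a_ua_t\asymp w$.

Lemma \ref{resample}(1) from $s$ to $t$ costs $a_t/e$. If $u\le s$ or $d_{s-1}\le a_u$, this gives \eqref{gain} with $w'=Ba_ue$. Otherwise put $e'=\min(d_{s-1},e)$ and $a'=\max(d_{u+1},a_t)$. There are two further ways to proceed:
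\begin{itemize}
\item Lemma \ref{resample}(2) from $s-1$ to $u+1$, at cost $a_ua'/e'^2$;
\item Lemma \ref{resample}(1) from $u+1$ to $t$, omitted if $a'=a_t$, and then from $s$ to $u$, at cost $a_ta_u/(a'e)$.
\end{itemize}
All three ways lead to $w'=Bee'\ge\Lambda w$. The product of the three costs is $(a_ua_t/ee')^2$. So one of them is at most $B(w/w')^{2/3}$, and \eqref{gain} follows.
\end{proof}

\section{Orbit segments without close returns}

Let $\cW\subset\bT$ be chosen independently of the coefficients. We kill a path when it is reflected in $\cW$, has $Y>n^3$, or misses the table. Let $K_\dagger$ be the resulting operator on $L^2(\mu)$.

\begin{pro}\label{compact}
With probability $1-O(r^{0.01})$ there is a set $\cV$ of at most $\exp(r^{-0.95})$ functions with the following property. For every $f$ with $|f|\le1$, both $K_\dagger^nf$ and $K_\dagger^{*n}f$ lie within $r^{0.53}$ of $\cV$ in $L^2$.
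\end{pro}

Put $n_0=n/128$. We compare two paths $z_i,z_i'$ that have the same initial line and frozen layers, and independent refreshed layers. Let $\Delta_i=|x_i-x_i'|$ and $r^{0.9}\le\ell\le\ell_*$.

\begin{lem}\label{separate}
With probability at most $\sigma^2$, the first path is $\ell$-separated with $Y\le n^3$ on $[0,n_0-10]$, and $\Delta_i\le c\ell$ throughout this interval.
\end{lem}
\begin{proof}
Condition on the table formed by the layers of scale greater than $\ell/1000$. As in \S\ref{fresh}, we may refresh all other layers, with those of scale greater than $\sigma$ shared by the two paths. The pair becomes a Markov chain whose operator $Q$ preserves $\mu\times\mu$.

Let $w$ be a line crossing this table with $\sin\theta\ge n^{-2}$. Write $w'-w=\alpha X^-+\beta X^+$, where $X^-$ and $X^+$ are the rotations of $w$ about its initial and final points. Let $\Omega$ consist of such pairs $(w,w')$ with $|\alpha|,|\beta|\le c'\ell$. On $\Omega$, whatever the finer layers are, the initial positions of $w$ and $w'$ differ by an amount comparable to $|\beta|$, up to $o(|\alpha|)$. For the final positions, $\alpha$ and $\beta$ exchange roles. We claim that for $g$ supported in $\Omega$,
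\begin{equation}\label{hardy}
\|g\|^2\le n^{o(1)}\big(2\|g\|^2-\|Qg\|^2-\|Q^*g\|^2\big).
\end{equation}

The difference $\|g\|^2-\|Qg\|^2$ is the mean variance of $g$ after one step. Suppose that a kick changes the map $T$ of the second path into $\widetilde T$, and put $\Phi=\widetilde TT^{-1}$. Given the other layers, only boundedly many bumps of one layer affect a reflection. So this variance, multiplied by $C\log(1/\sigma)$, bounds the sum of
\[
\bE\iint|g(w,\Phi w')-g(w,w')|^2\,d\mu(w')\,d\mu(w)
\]
over the refreshed bumps of scale at least $\sigma$. Here $w$ ranges over the lines that the kick does not affect.

Fix $w$ and a large constant $M$. For dyadic $d\ge C\sigma$, consider the sector $d\le|\beta|<2d$, $|\alpha|\le|\beta|$. Cut it into boundedly many parts $S$, according to the cell of scale about $cd$ that contains the initial position of $w'$. That bump does not affect $w$. With probability at least $1/2$, its kick changes $\xi_1$ by at least $1/2$. By \eqref{speed}, each of the first $N_0=\lceil M/\ep\rceil$ iterates of $\Phi$ then moves $\alpha$ in the same direction, by an amount comparable to $\ep d$. The total change of $\beta$ is $o(d)$. Since $\Phi$ preserves area,
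\[
\int_S|g|^2\le\frac2{N_0}\sum_{i<N_0}\int_{\Phi^iS}|g|^2+2N_0^2\int|g\circ\Phi-g|^2 .
\]
A point lies in at most $C/\ep$ of the sets $\Phi^iS$. So the first term is at most $C/M$ times the integral of $|g|^2$ over $\{d/2\le|(\alpha,\beta)|\le CMd\}$.

For the sectors $|\beta|\le|\alpha|$, use $Q^*$. For the square $|\alpha|,|\beta|\le C\sigma$, kick the layer of scale $\sigma$ of the second path. The first terms add up to at most $CM^{-1}\log M\,\|g\|^2\le\frac12\|g\|^2$. This proves \eqref{hardy}.

If $\|f\|=1$ and $g=1_\Omega Qf$, then $\|g\|^2\le\|Q^*g\|$. Hence $\|Qg\|\le\|Qg\|\,\|Q^*g\|/\|g\|^2\le1-n^{-o(1)}$ by \eqref{hardy}. After two steps the pair has density at most $B\sigma^{-2}$, by Lemma \ref{kick}. So it stays in $\Omega$ with probability at most $B\sigma^{-2}\exp(-n^{1-o(1)})$.
\end{proof}

Let $E_\ell$ be the event that a path has $Y\le n^3$ on $[0,n_0-3]$ and $\ell\le\min(d[0,n_0-3],\ell_*)<2\ell$. By Lemma \ref{one}, $\bP(E_\ell)\le\ell r^{-o(1)}$.

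\begin{lem}\label{meet}
The probability that both paths lie in $E_\ell$ and $|z_{n_0-2}-z'_{n_0-2}|\le B\sigma$ is at most $\sigma^2r^{-0.909}$.
\end{lem}
\begin{proof}
By Lemma \ref{separate}, we may assume that $\Delta_i$ exceeds $c\ell$ by time $n_0-10$. We have $\Delta_0,\Delta_1\le C\sigma$ and $\Delta_{i+1}\le C(\Delta_i+\Delta_{i-1}+\sigma)$. So each of the ranges $[\ell r^{0.003},\ell r^{0.002})$ and $[\ell r^{0.002},\ell r^{0.001})$ contains at least $cL$ record values $\Delta_i$.

At such a time, $x_i'$ is at distance at least $\Delta_i$ from every other position of both paths, and likewise for $x'_{i+1}$ and $\Delta_{i+1}$. We may therefore kick the second path as in Lemma \ref{resample}, leaving the whole first path unchanged.

Suppose that $\Delta_{i+1}\ge\ell r^{0.004}$ at some record $i$ of the first range. Two kicks, at $i$ and $i+1$, give the bound $B\sigma^2\ell^{-2}r^{-0.008}\bP(E_\ell)$, which suffices.

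Otherwise, kick once at each of $cL$ records of the first range, from last to first. This shows that the alternative has probability at most $(Br^{0.001})^{cL}\le\varpi:=e^{-c'L^2}$. If in addition $\Delta_{i+1}\ge\varpi^{1/4}$ at some record of the second range, we first use two kicks there, and get $B\sigma^2\varpi^{1/2}$. In the remaining case, single kicks at the records of the second range give $(B\varpi^{1/4}/r)^{cL}\le e^{-c''L^3}\le\sigma^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Write $K_\dagger^{n_0}=A+A'$, where $A$ comes from the paths for which $[0,n_0-3]$ is $r^{0.9}$-separated. By Lemma \ref{kick}, the last two steps have a density at most $B\sigma^{-2}$, supported in a ball of radius $B\sigma$. So Lemma \ref{meet}, summed over dyadic $\ell$, bounds the Hilbert--Schmidt norm: $\bE\|A\|_{HS}^2\le r^{-0.91}$. With probability $1-r^{0.01}$, the operator $A$ is therefore within $r^{0.01}$ of an operator of rank at most $r^{-0.94}$.

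Expand $K_\dagger^n=(A+A')^{128}$. The sum of the terms with at most one factor $A'$ is within $O(r)$ of an operator of rank $O(r^{-0.94})$. Under it, or under its adjoint, the image of the unit ball has an $O(r)$-net of size $\exp(CLr^{-0.94})$.

The other terms form a positive operator $G$ with $G1\le1$ and $G^*1\le1$. It involves only paths with $D\le r^{0.9}$. By Proposition \ref{two}, $\bE\int G1\le r^{1.08-o(1)}$. So $\int G1\le r^{1.065}$ with probability $1-O(r^{0.01})$. This bounds $\|Gf\|^2$ and $\|G^*f\|^2$ whenever $|f|\le1$.
\end{proof}

\section{Lines through a typical boundary point}\label{pencils}

In this section we prove Proposition \ref{sets}. Fix a small $\eta>0$. Draw the table $h$ and an independent uniform position $x$, and put $P=\gamma(x)$. We identify a line through $P$ with its coordinate $\phi$, and write $|\cdot|$ for the length of a set of directions. An incoming direction $\phi$ is reflected to $\bar\phi=2x-\phi$. We use only directions making an angle at least $\eta/2$ with the tangent. Put $u^-=u_0$ on incoming directions and $u^+=u_1$ on outgoing ones. By hypothesis, with probability $1-O(r^{0.01})$,
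\begin{equation}\label{inv}
|\{\phi:u^-(\phi)\ne u^+(\bar\phi)\}|\le r^{1.04}.
\end{equation}

Let $\delta=r^{1.003}$. The {\it density} of a set at $\phi$ is its proportion in $[\phi-\delta,\phi+\delta]$. Call $\phi$ an {\it $\alpha$-jump} if $x-\phi\in[\alpha,\pi-\alpha]$ and both level sets of $u^-$ have density at least $\alpha$ at $\phi$. We shall show that with probability $1-o(1)$ there is no $5\eta$-jump.

From an outgoing direction we run a path for $n$ reflections forward, and from an incoming direction for $n$ reflections backward. Superscripts $+$ and $-$ refer to these two cases. By \eqref{adiabatic}, these paths have $Y\le n^3$. Let $H_\ell^\pm$ be the set of directions whose path has a position within $4\ell$ of $x$ with probability at least $1/4$. By Lemma \ref{one},
\begin{equation}\label{holes}
\bE|H_\ell^\pm|\le\ell r^{-o(1)}.
\end{equation}

\subsection{Independence from the slope of the mirror}
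Let $\ell$ be a scale comparable to $r$ or to $r^{1.002}$. Number its bumps cyclically. Choose a random residue class modulo $8$, and in it $\lfloor r^{0.005}/\ell\rfloor$ bumps at random. Their supports are disjoint, and we call them {\it walls}. Let $\cW$ be their union. We realize $x$ as a uniform point in the cell of a uniformly chosen wall, the {\it home wall}. Then $x$ is still uniform and independent of $h$. From now on we measure the cutoff $\eta/2$ from the tangent at the center of this cell.

Let $O^\pm$ be the set of directions whose path hits another wall with probability at least $1/10$. Given $h$ and $x$, each direction satisfies
\begin{equation}\label{other}
\bP(\phi\in O^\pm\mid h,x)\le Cnr^{0.005}.
\end{equation}
Let $F^\pm$ be the set of directions whose path avoids all walls with probability at least $1/2$.

Call $(\xi_1,\xi_2)$ the {\it shift} of a wall. The operator $K_\dagger$ does not depend on the shifts, so we can choose $\cV$ in Proposition \ref{compact} without reference to them. The function $K_\dagger^nu_{n+1}$ differs from $u_1K_\dagger^n1$ by at most $nr^2$ in expected $L^1$ norm. Approximate it by $g\in\cV$, and put $v^+=1_{\{g>1/4\}}$. Define $v^-$ in the same way from $K_\dagger^{*n}u_{-n}$. If $\cV$ does not exist, put $v^\pm=0$.

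With probability $1-O(r^{0.01})$, the lines with survival probability at least $1/2$ on which $v^\pm\ne u^\pm$ have measure $O(r^{1.06})$. The cells of the walls have total length about $r^{0.005}$. By Markov's inequality, with probability $1-O(r^{0.01})$,
\begin{equation}\label{pin}
|F^\pm\cap\{v^\pm\ne u^\pm\}|\le r^{1.04}.
\end{equation}

Let $\cD$ consist of the walls, the choice of home wall, the functions $v^\pm$ on $\cL$, and all coefficients other than the shifts. Given the walls and those coefficients, the shifts are independent, and $(v^-,v^+)$ has entropy $O(r^{-0.95})$. So its mutual informations with the individual shifts add up to $O(r^{-0.95})$. There are at least $cr^{-0.995}$ walls, so for the home wall this information is $O(r^{0.045})$.

By Pinsker's inequality, the law of $(\cD,x,P)$ is within $O(r^{0.02})$ in total variation of the law in which the home shift is independent of $(\cD,x)$. We call the latter the {\it independent law}. Under it, $P=\gamma_0(x)+\zeta$. The curve $\gamma_0$ is determined by $\cD$, and $\zeta$ is uniform in a rectangle with sides $2\ep\ell$ and $2\ep\ell^2$. The velocity of $\gamma_0$ has components $O(1)$ and $O(\ell)$ along these sides. Hence, under the independent law:
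\begin{equation}\label{unif}
\begin{gathered}
\text{given $(\cD,P)$, the position $x$ is uniform on a subset $I$ of the home cell,}\\
\text{and $I\supset[x-t,x+t]$ with probability at least $1-Ct/(\ep\ell)$.}
\end{gathered}
\end{equation}

\begin{lem}\label{overlap}
Let $S^\pm$ be sets of directions determined by $(\cD,P)$. Suppose that $|S^-\cap(2x-S^+)|\le r^{1.03}$ with probability $1-O(r^{0.01})$. Fix $\alpha>0$. With probability $1-o(1)$, there is no $\phi$ such that $S^-$ has density at least $\alpha$ at $\phi$ and $S^+$ has density at least $\alpha$ at $\bar\phi$.
\end{lem}
\begin{proof}
We may use the independent law. Let $f(y)=|S^-\cap(2y-S^+)|$. By \eqref{unif}, the set $\{y\in I:f(y)>r^{1.03}\}$ has expected length $O(r^{1.01})=o(\delta)$.

Suppose that $\phi$ exists, and restrict $S^\pm$ to the two windows of radius $\delta$. The corresponding overlap is at most $2\delta$, and its integral over $|y-x|\le\delta$ is at least $2\alpha^2\delta^2$. So $f\ge\alpha^2\delta/2>r^{1.03}$ on a subset of $[x-\delta,x+\delta]$ of length at least $\alpha^2\delta/2$. This interval lies in $I$ with probability $1-o(1)$. The lemma follows.
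\end{proof}

\subsection{Jumps occur only near returns}
Let $\rho$ be the scale comparable to $r^{1.002}$. Let $Z$ be the set of $\phi$ such that $H_\rho^-$ has density greater than $\eta/10$ at $\phi$, or $H_\rho^+$ has density greater than $\eta/10$ at $\bar\phi$.

\begin{lem}\label{jumps}
With probability $1-o(1)$, every $\eta$-jump lies in $Z$.
\end{lem}
\begin{proof}
When there is an $\eta$-jump $\phi\notin Z$, select one as a measurable function of $h$ and $x$. Use walls of scale $\rho$. By \eqref{other}, outside an event of probability $o(1)$, the sets $O^\pm$ have density at most $\eta/100$ at $\phi$ and $\bar\phi$. The complement of $F^\pm$ lies in $H_\rho^\pm\cup O^\pm$.

Put $S^-=F^-\cap\{v^-=1\}$ and $S^+=F^+\cap\{v^+=0\}$. By \eqref{inv} and \eqref{pin}, these sets have density at least $\eta/2$ at $\phi$ and $\bar\phi$. The same two estimates show that they satisfy the hypothesis of Lemma \ref{overlap}. So this situation has probability $o(1)$.
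\end{proof}

\subsection{Proof of Proposition \ref{sets}}
Now use walls of scale about $r$. We discard events of probability $o(1)$ as we go. By \eqref{holes}, $Z$ is covered by $r^{-0.002}$ intervals of length $\delta$, which depend only on $h$ and $x$. By \eqref{other}, the sets $O^\pm$ therefore have density at most $\eta/100$ at $\phi$ and $\bar\phi$ for every $\phi\in Z$.

Let $G^\pm$ be the set of directions whose path, with probability at least $1/10$, hits the home wall before any other wall. These sets are determined by $(\cD,P)$. Both $H_\rho^\pm$ and the complement of $F^\pm$ lie in $G^\pm\cup O^\pm$. A return to $x$ in the past and one in the future have different sums. So Proposition \ref{two} gives
\[
\bE|G^-\cap(2x-G^+)|\le r^{1.2-o(1)},
\]
and Lemma \ref{overlap} applies to $G^\pm$.

Suppose that there is a $5\eta$-jump $\phi$. Then $G^-$ at $\phi$, or $G^+$ at $\bar\phi$, has density less than $\eta/20$. By \eqref{inv} and time reversal, we may assume the former, for a $4\eta$-jump. By Lemma \ref{jumps} and \eqref{pin}, the direction $\phi$ has three properties:
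\begin{itemize}
\item it makes an angle at least $2\eta$ with the tangent at the center of the home cell;
\item $G^-$ has density less than $\eta/20$ there;
\item $F^-\cap\{v^-=0\}$ and $F^-\cap\{v^-=1\}$ have density at least $2\eta$ there.
\end{itemize}
These depend only on $(\cD,P)$. Select a direction $\phi_*$ having them, as a measurable function of $(\cD,P)$. By \eqref{pin} it is an $\eta$-jump, so $\phi_*\in Z$. The density of $H_\rho^-$ at $\phi_*$ is less than $\eta/10$. Hence $H_\rho^+$ has density greater than $\eta/10$ at $2x-\phi_*$.

Let $H'$ be the set of outgoing directions whose path, with probability at least $1/10$, first meets $\cW$ in the home wall and along a line passing within $C\rho$ of $P$. Let $H''$ be the set of those whose path hits the home wall twice with probability at least $1/20$. Then $H_\rho^+\subset O^+\cup H'\cup H''$. By Proposition \ref{two}, $|H''|=o(\delta)$. A reflection as in the definition of $H'$ lies within $B\rho$ of $x$, so Lemma \ref{one} gives $|H'|\le r^{1.001}$.

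It follows that $2x-\phi_*$ belongs to the set $Z'$ of points where $H'$ has density at least $\eta/20$, and $|Z'|=O(r^{1.001})$. Both $\phi_*$ and $Z'$ are determined by $(\cD,P)$. Under the independent law, $|I|\ge r^{1.0005}$ with probability $1-o(1)$. So \eqref{unif} shows that the event just described has probability $o(1)$.

Thus, with probability $1-o(1)$, there is no $5\eta$-jump. The density of $\{u^-=1\}$ is continuous in $\phi$, so $u^-$ is then constant outside a set of length $O(\eta)$. Letting $\eta\to0$, we see that $u_0(z_0)$ agrees with a function of $x_0$ outside a set of expected measure $o(1)$. Likewise $u_1(z_1)$ agrees with a function of $x_1$. These two functions agree outside a set of expected measure $o(1)$. The density of $(x_0,x_1)$ is bounded below away from the diagonal, so both are asymptotically constant. \qed

\section{Joining two orbit segments}\label{splicing}

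We now consider true orbits and prove Proposition \ref{splice}. Let $\cH_I$ be the restriction of the matrix \eqref{hess} to an interval $I$.

\begin{lem}\label{green}
Let $0\in I\subset[-t,t]$. Outside an event of probability $O(t^{-4})$, an orbit in $\cL_h$ has $\sin\theta_i\ge t^{-3}$ for $|i|\le t+1$, and
\[
\|\cH_I^{-1}\|\le t^{20},\qquad|\cH_I^{-1}(0,e)|\le1/t\quad\text{for }e\in I\cap\{-t,t\}.
\]
\end{lem}
\begin{proof}
The bound on the angles follows from the invariance of $\mu$. For large $t$ there is an integer $j\in[\log^3t,\log^7t]$ such that $[j,10j]$ meets no gap. These layers have amplitude $t^{-o(1)}$. By Lemma \ref{one} with $m=t^4$, we may assume that the segment is $2^{-4j}$-separated. By \S\ref{fresh}, we may then refresh the layer $5j$, of amplitude $\ep$. At each reflection, single out the bump of this layer whose cell contains the position computed without the layer.

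Condition on the orbit and on all other coefficients. The coefficient vectors of these bumps remain independent. The $i$-th lies on the segment of the cube along which $h(x_i)$ and $h'(x_i)$ are constant. Moving along it adds a multiple of $1-\cos(x-x_i)$ on the core. Its density there is proportional to $R(x_i)$, since $|\pa p/\pa x|=R\sin\theta$ at fixed $\phi$ in \eqref{refl}. The range of $\xi_3$ on the segment is at least the distance from the original vector to the boundary of the cube. So we may assume that all these ranges exceed $t^{-6}$. We may also assume that $[1,t]$ and $[-t,-1]$ each contain $t/10$ disjoint consecutive pairs whose ranges exceed $1/100$.

The diagonal entries of $\cH$ are now independent, with densities at most $t^{10}$, and the other entries are fixed. Wegner's estimate \cite{We} bounds the probability of an eigenvalue in $[-\lambda,\lambda]$ by $C\lambda$ times the sum of the bounds on the densities. Hence $\|\cH_{I'}^{-1}\|\le t^{20}$ for all subintervals $I'$, outside an event of probability $O(t^{-7})$.

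Let $A_i\in SL_2(\bR)$ be the transfer matrices of $\cH\psi=0$ in the coordinates $\sqrt{b_i}(\psi_i,\psi_{i+1})$. Changing $R(x_i)$ multiplies $A_i$ by a lower shear on the left, or equivalently by an upper shear on the right. The parameters of these shears are comparable to the change. Put $Q_if=\bE f\circ A_i$ on $L^2(\bR^2)$. The sector argument of Lemma \ref{separate}, with $\Phi$ now an exact shear, gives $\|Q_iQ_{i+1}\|\le1-c\ep^2$ for each of our pairs. Therefore $A=A_t\cdots A_1$ satisfies
\[
\bE\|A\|^{-1}\le C\,\bE\,\mathrm{area}\{v:|v|\le1,\ |Av|\le1\}\le Ce^{-c\ep^2t}.
\]
So we may assume $\|A\|\ge e^{\sqrt t}$.

A solution $\psi$ is recovered on $[1,t]$ from $\psi_0$ and $\psi_{t+1}$ by means of $\cH_{[1,t]}^{-1}$. Solving the formula for $\psi_1$ for $\psi_{t+1}$ gives $\|A\|\le t^C/|\cH_{[1,t]}^{-1}(1,t)|$. Finally,
\[
\cH_I^{-1}(0,t)=-\cH_I^{-1}(0,0)\,b_0\,\cH_{[1,t]}^{-1}(1,t).
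\]
This proves the bound for $e=t$, and the case $e=-t$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{splice}]
Fix a large integer $k_0$. Put $t_i=\lceil(k_0+|i|)^{1/2}\rceil$ and $w_i=e^{-t_i}$. For an integer $N$, let $I_i=[i-t_i,i+t_i]\cap(-N,N)$. Let $\Gamma_N$ be the set of orbits such that, for all $|i|<N$, the conclusion of Lemma \ref{green} holds on $I_i$ with center $i$ and $t=t_i$, and $x_i$ is at least $t_i^{-4}$ from the ends of the arcs. Its complement in $\cL_h$ has expected measure $O(1/k_0)$.

With probability $1-O(1/k_0)$, therefore, $\Gamma_N$ fills half of $\cL_h$ for infinitely many $N$. Since $k_0$ is arbitrary, it suffices to treat such a table. For each such $N$, let $S$ be the intersection of $\Gamma_N$ with a very small square, chosen so that $\mu(S)\ge c$. The size of the square, and the constants after \eqref{linear}, may depend on $k_0$ but not on $N$.

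\medskip\noindent{\bf A linear estimate.} Call a tridiagonal matrix $\widetilde\cH$ on $(-N,N)$ {\it admissible} if, for each $i$, its rows in $I_i$ are entrywise within $t_i^{-100}$ of those of some orbit in $\Gamma_N$. Suppose that $\widetilde\cH\psi=f$. Express $\psi_i$ by means of the inverse of the matrix of that orbit on $I_i$. The boundary terms and the perturbation contribute at most $Ct_i^{-1}\max_{|j-i|\le t_i+1}|\psi_j|$. The weights $w_j$ are comparable on this range, so
\begin{equation}\label{linear}
\|\psi\|_w:=\max_i|\psi_i|/w_i\le C\max_it_i^{21}|f_i|/w_i.
\end{equation}
The same holds with all weights equal to $1$. Hence $|\widetilde\cH^{-1}(i,j)|\le Ct_j^{21}$.

\medskip\noindent{\bf The joined orbit.} For $z,z'\in S$, let $y=(y_i)_{|i|\le N}$ have the arclength coordinates of $z$ for $i\le0$ and those of $z'$ for $i\ge1$. Let $\cH(z,z')$ have the rows of $z$ for $i\le0$ and those of $z'$ for $i\ge1$. It is admissible if the square is small.

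The curvature varies by at most $C\exp(-ct_i^{1/10})$ over a distance $w_i$. So on the ball $\|\psi\|_w\le1$, the Hessian at $y+\psi$ is admissible, and differs from $\cH(z,z')$ by at most $t_i^{-101}$ in row $i$. The gradient of the length at $y$ is supported on $\{0,1\}$, and tends to $0$ with the size of the square. By \eqref{linear} and the contraction principle, there is a unique orbit $[z,z']=y+\psi$ in this ball with $\psi_{\pm N}=0$, and it has $\|\psi\|_w\le1/10$. It visits the same arcs as $y$.

The map $\Theta(z,z')=([z,z'],[z',z])$ is injective on $S\times S$. Indeed, the image determines the endpoints of $z$, and determines $z$ up to $1/5$ in $\|\cdot\|_w$. The uniqueness just proved, applied with $z'=z$, then determines $z$. The same holds for $z'$.

\medskip\noindent{\bf The Jacobian.} Near each of the four orbits, $(s_{-N},s_N)$ are coordinates in which $\mu$ has density proportional to $\prod b_i/|\det\cH_{(-N,N)}|$. In these coordinates $\Theta$ exchanges the two final points. Since $\sum t_i^{21-100}<\infty$, the determinant for $[z,z']$ is comparable to $\det\cH(z,z')$. For the same reason, the product of all the $b_i$ for the two joined orbits is comparable to that for $z$ and $z'$.

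For $\widetilde\cH=\cH(z,z')$, let $U_i$ be the minor on $(-N,i]$ and $V_i$ the minor on $[i,N)$. Then
\[
\det\widetilde\cH=U_0V_1-\widetilde\cH_{01}\widetilde\cH_{10}U_{-1}V_2.
\]
By Cramer's rule, the bounds on the entries $(0,0)$, $(1,1)$ and $(0,1)$ of $\widetilde\cH^{-1}$ show that $U_{-1}V_1$, $U_0V_2$ and $U_{-1}V_2$ are $O(|\det\widetilde\cH|)$. Hence
\[
|\det\cH(z,z')|\asymp|(U_0,U_{-1})|\,|(V_1,V_2)|.
\]
The first factor depends only on $z$ and the second only on $z'$. These factors cancel in the Jacobian of $\Theta$, which is therefore at least $c$.

Consider the law of the word of $[z,z']$ on $[-N,N]$, under normalized Liouville measure on $\cL_h\times\cL_h$ restricted to $S\times S$. It has mass at least $c$. It is at most the product of the laws of the past and the future. By the Jacobian bound and injectivity, it is also at most $C$ times their joint law. So these two laws are at total variation distance at most $1-c'$, uniformly in $N$. Letting $N\to\infty$ gives $\beta(1)<1$.
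\end{proof}

\end{document}
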